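\documentclass[leqno,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem*{Thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The critical catenoid and its Morse index]{A characterisation of the critical catenoid by its Morse index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the flat equatorial disk and the critical catenoid are the only embedded free boundary minimal surfaces in the Euclidean unit three-ball whose Morse index is at most four.
\end{abstract}
\maketitle

\section{Introduction}

A compact surface in the unit ball $B^3\subset\R^3$ is a free boundary minimal surface if its mean curvature vanishes and it meets $\partial B^3$ at a right angle along its boundary. Its area is then stationary under deformations that keep the boundary on the sphere. Its Morse index counts the independent deformations that decrease area to second order.

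Every compact orientable surface with boundary can be embedded in $B^3$ in this way \cite{KKMS}. Two examples are expected to be simpler than all the others in every respect: the flat equatorial disk and the critical catenoid. Ambrozio and Nunes \cite{AN} characterised them by a curvature pinching condition, and asked whether the critical catenoid can be recognised from its Morse index alone. That index turned out to be four, and it has since been conjectured that no other surface has index four (see \cite{Tra1} and \cite{Li}, Open Question 6). We prove this for embedded surfaces, with no assumption on topology or symmetry.

\begin{Thm}
Let $\Sigma$ be a compact, connected, embedded free boundary minimal surface in $B^3$ of Morse index at most four. Then
\begin{itemize}
\item[$i)$] either the index is one and $\Sigma$ is a flat equatorial disk;
\item[$ii)$] or the index is four and $\Sigma$ is a critical catenoid.
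\end{itemize}
\end{Thm}

The bound is sharp, as there is an embedded example of index five (\cite{KS}, Theorem 1.5). The result is the free boundary counterpart of the following theorem, on which the proof of the Willmore conjecture \cite{MN} relies.

\begin{Thm}[Urbano \cite{Urb}]
A closed orientable minimal surface in $S^3$ of Morse index at most five is an equator or a Clifford torus.
\end{Thm}

Urbano's argument does not carry over directly, because the components of the unit normal do not satisfy the boundary condition of the second variation. Our proof does use conformal transformations, but it applies them to a dual surface in Minkowski space.

The Theorem also covers immersed surfaces of genus zero: index four forces the first Steklov eigenvalue to be one, and they are then embedded (\cite{FS}, Proposition 8.1). We do not treat non-embedded surfaces of other topological types.

\section{The flat equatorial disk and the critical catenoid}

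The flat equatorial disk has index one, and by Nitsche's theorem \cite{Nit} there is no other free boundary minimal disk in $B^3$. The critical catenoid is the piece of a catenoid, centred at the origin, that meets $\partial B^3$ orthogonally. Fraser and Schoen (\cite{FS}, Theorem 1.2) proved that it is the only free boundary minimal annulus with first Steklov eigenvalue one. It is now known to be the only embedded annulus \cite{PZ}. Its index was computed by Devyver \cite{Dev}, Smith and Zhou \cite{SZ}, and Tran \cite{Tra1}.

By \cite{Dev} and \cite{Tra1}, an embedded surface of index four is a radial graph of genus zero with first Steklov eigenvalue one. By \cite{ACS}, it has $b\le13$ boundary components. Tran \cite{Tra2} recently ruled out several symmetry groups, and records the cases $3\le b\le13$ as open. (The statement of our Theorem was announced in the 2016 preprint \cite{Ann}, but the later literature treats it as a conjecture. We use nothing from that preprint.)

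Let us fix notation. We write $x$ for the position vector, $N$ for a unit normal, $A=dN$, and $\nu$ for the outward conormal. A prime denotes the derivative with respect to arc length along a boundary, and $T=x'$. For a vector $e$ we put $x_e=\la x,e\ra$, and define $N_e$ and $T_e$ likewise. The surface is analytic up to the boundary. Along $\partial\Sigma$ we have $\nu=x$ and, for some function $k$,
\begin{equation}\label{frame}
N'=kT,\qquad \partial_\nu N=-kx,\qquad T'=-x-kN.
\end{equation}
The Morse index is the index of the quadratic form
\[
Q(u)=\int_\Sigma\left(|\nabla u|^2-|A|^2u^2\right)-\int_{\partial\Sigma}u^2 .
\]
Jacobi functions are solutions of $\Delta u+|A|^2u=0$. Examples are $N_e$, the support function $\zeta=\la x,N\ra$, and the functions $\la e\times x,N\ra$, which lie in $\ker Q$. One has $Q(N_e)=-2\int_\Sigma N_e^2$ (\cite{FS}, Theorem 3.1).

On a critical catenoid, $|A|^2x_e^2=2N_e^2$ for every $e$ orthogonal to the axis. The corresponding pinching inequality will appear in Lemma \ref{pinch}.

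\section{Proof of the Theorem}

From now on $\Sigma$ is embedded, not flat, and of index at most four, with boundary components $\Gamma_1,\dots,\Gamma_b$. We first prove that $b\le3$. Most of the work goes into excluding $b=3$. In that case we find a plane of symmetry and bound the size of the boundary curves. We then show that the index hypothesis forces a certain integral $J$ to be non-positive, while those bounds force it to be positive.

We use the following elementary fact, also within a symmetry class.
\begin{itemize}
\item[(P)] If $Q\le0$ on an $n$-dimensional space that meets $\ker Q$ trivially, then the index is at least $n$.
\end{itemize}
We have $Q(\zeta)=0$ and $Q(\zeta,u)=-\int_{\partial\Sigma}ku$. Moreover $k\not\equiv0$, since otherwise $\zeta$ would have zero Cauchy data and $\Sigma$ would be flat. Adding $\zeta$ to a space of test functions therefore gives:
\begin{itemize}
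\item[(P$'$)] If $Q$ is negative definite on an $n$-dimensional space of functions with $\int_{\partial\Sigma}ku=0$, then the index is at least $n+1$.
\end{itemize}

\subsection{At most three boundary components}

The first lemma is known \cite{Dev,Tra1}. We recall the argument.

\begin{lemma}\label{basic}
\begin{itemize}
\item[$i)$] If $\int_{\partial\Sigma}u=0$, then $\int_\Sigma|\nabla u|^2\ge\int_{\partial\Sigma}u^2$, with equality only for $u=x_e$.
\item[$ii)$] For a suitable choice of $N$, we have $\zeta>0$ in the interior of $\Sigma$ and $k>0$ on $\partial\Sigma$.
\item[$iii)$] The curves $\Gamma_i$ bound disjoint strictly convex disks $O_i\subset S^2$ with outward normal $N$. Radial projection maps $\Sigma$ homeomorphically onto the complement of their interiors.
\end{itemize}
\end{lemma}

\begin{proof}
The form $Q$ is negative definite on the span of the Steklov eigenfunctions with eigenvalue at most one. This span contains $1,x_1,x_2,x_3$, which proves $i)$.

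If $\zeta$ changed sign, the first Dirichlet eigenfunction of the Jacobi operator would have negative eigenvalue. Together with $N_1,N_2,N_3$, it would give index at least five by (P$'$). So $ii)$ follows from the maximum principle and the Hopf lemma.

Each $\Gamma_i$ is now simple and strictly convex, so it bounds a convex disk $O_i$. The geodesic of $\Sigma$ leaving $x\in\Gamma_i$ orthogonally is $(1-t)x+t^2kN/2+O(t^3)$. Hence a collar of $\Gamma_i$ projects homeomorphically to the outer side of $O_i$. After gluing in the disks $O_i$, radial projection becomes a covering of $S^2$, which proves $iii)$.
\end{proof}

Each $O_i$ lies in an open hemisphere, and $|\Gamma_i|<2\pi$.

\begin{proposition}
We have $b\le3$.
\end{proposition}

\begin{proof}
Let $C\subset S^2$ be a strictly convex disk with boundary curvature $\kappa$, and let $Q_C(u)=\int_C(|\nabla u|^2-2u^2)$. We claim that
\begin{equation}\label{cap}
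Q_C(u)\ge0\quad\text{whenever}\quad\int_{\partial C}u=0 .
\end{equation}
The first non-zero Neumann eigenvalue of $C$ is greater than $2$ \cite{Esc}. So $Q_C$ has index one, and we can solve $\Delta v+2v=0$, $\partial_\nu v=1$. The tensor $E=\nabla^2v+v\,g_{S^2}$ is trace-free and divergence-free. As in Reilly's formula,
\[
0\le\int_C|E|^2=\int_{\partial C}E(\nabla v,\nu)=-\int_{\partial C}\left(v+\kappa+\kappa v'^2\right).
\]
Thus $Q_C(v)=\int_{\partial C}v<0$. Since $Q_C(v,u)=\int_{\partial C}u$, the claim follows.

The Gauss map sends $\Gamma_i$ diffeomorphically onto the boundary of the polar disk $C_i$ of $O_i$. This disk has area $2\pi-|\Gamma_i|$ and boundary length element $k\,ds$. By \eqref{frame}, a collar of $\Gamma_i$ is mapped to the outside of $C_i$. Gluing the $C_i$ to $\Sigma$, we obtain a branched covering of $S^2$ by a sphere $\widehat\Sigma$. By the Gauss--Bonnet theorem, its degree is $d=b-1$.

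Let $\widehat Q(u)=\int_{\widehat\Sigma}(|\nabla u|^2-2u^2)$ in the pulled back metric. For a generic rational map of degree $d\geq 1$, this form has index $2d-1$ and nullity $3$ \cite{EK,MR}. By continuity of eigenvalues, the Laplace eigenfunctions of $\widehat\Sigma$ with eigenvalue at most $2$ span a space of dimension at least $2d+2=2b$.

The conditions $\int_{\Gamma_i}ku=0$, $i=1,\dots,b$, leave a subspace of dimension at least $b$. On it, by \eqref{cap},
\[
Q(u)=\widehat Q(u)-\sum_iQ_{C_i}(u)-\int_{\partial\Sigma}u^2\le0 .
\]
In case of equality, $u$ is an eigenfunction with eigenvalue $2$ that vanishes on $\partial C_1$. Since $C_1$ lies in an open hemisphere, $u$ vanishes on $C_1$, hence everywhere. By (P$'$), $b+1\le4$.
\end{proof}

Nitsche's theorem excludes $b=1$. If $b=2$, then $\Sigma$ is a critical catenoid, by Lemma \ref{basic} and the theorem of Fraser and Schoen. \emph{For the rest of the paper we assume that $b=3$, and look for a contradiction.}

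\subsection{A plane of symmetry}

Call a harmonic map $V:\Sigma\to\R^m$ \emph{flux-free} if $\int_{\Gamma_i}\partial_\nu V=0$ for each $i$. The next lemma uses harmonic conjugation in the manner of \cite{HPS}.

\begin{lemma}\label{flux}
If $V$ is flux-free, then $\int_\Sigma|\nabla V|^2\le\int_{\partial\Sigma}|V'|^2$. The inequality is strict if $V=Bx$ on some $\Gamma_i$, with $B$ an injective linear map.
\end{lemma}

\begin{proof}
Since $\Sigma$ has genus zero, $V$ has a harmonic conjugate $V^*$, which we take with mean zero on $\partial\Sigma$. Then
\[
\int_\Sigma|\nabla V|^2=\int_\Sigma|\nabla V^*|^2=-\int_{\partial\Sigma}\la V^*,V'\ra ,
\]
and the inequality follows from Cauchy--Schwarz and Lemma \ref{basic}.

If equality holds, $V'$ is a linear function of $x$. If also $V=Bx$ on $\Gamma_i$, then $\Gamma_i$ is a closed orbit of a linear vector field in $\R^3$. It is therefore planar, hence a circle. If $e$ spans its axis, $\la e\times x,N\ra$ has zero Cauchy data on $\Gamma_i$. So $\Sigma$ is a surface of revolution, which is impossible when $b=3$.
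\end{proof}

A pair of pants has an anticonformal involution $\tau$ that preserves each boundary component. Its fixed set consists of three arcs, which cut the surface into two disks.

\begin{proposition}
The involution $\tau$ is induced by the reflection in a plane through the origin.
\end{proposition}

\begin{proof}
Regard $\R^3$ as the imaginary quaternions. Given quaternions $q_0,\dots,q_3$, let $V$ be harmonic with $V=q_ix$ on $\Gamma_i$, and put $F=q_0x+V$. We ask that $V$ be flux-free and that $\int_{\partial\Sigma}F\circ\tau=0$. These are $12$ linear conditions on $16$ real unknowns, so they have a non-zero solution.

Since $|F|$ is constant on each $\Gamma_i$, and $x$ is harmonic with $\partial_\nu x=x$, Lemmas \ref{basic} and \ref{flux} give
\begin{align*}
0&\le\int_\Sigma|\nabla(F\circ\tau)|^2-\int_{\partial\Sigma}|F\circ\tau|^2
=\int_\Sigma|\nabla F|^2-\int_{\partial\Sigma}|F|^2\\
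&=\int_\Sigma|\nabla V|^2-\int_{\partial\Sigma}|V|^2
\le\int_{\partial\Sigma}\left(|V'|^2-|V|^2\right)=0 .
\end{align*}
The equality cases show that $q_1=q_2=q_3=0$, and then that $x\circ\tau=Rx$ for a matrix $R$. This matrix is conformal on an open set of planes and maps $\partial\Sigma$ into $S^2$, so it is orthogonal. It is an involution other than the identity. It fixes arcs on which $\zeta>0$, so its fixed subspace is a plane.
\end{proof}

Take this plane to be $\{x_3=0\}$. We identify it with $\mathbb C$, call its vectors horizontal, and denote their real inner product by a dot. Write
\[
x=(z,\psi),\qquad N=(n,N_3),\qquad r=|z|,\qquad W=N_3z-\psi n .
\]
The functions $1,x_1,x_2$ are even and $\psi$ is odd. Hence $Q$ \emph{has index three on even functions and index one on odd functions.}

By Courant's theorem $\psi$ has two nodal domains, so $H=\Sigma\cap\{\psi\ge0\}$ is a disk. Its boundary consists of the arcs $\gamma_i=\Gamma_i\cap H$ and three \emph{mirror arcs} in $\{\psi=0\}$. We orient $H$ by $N$, number the $\gamma_i$ in cyclic order, and put $\gamma=\bigcup\gamma_i$. On the mirror arcs, $\im(\bar zz')=\zeta\ge0$. On $\gamma$ we have $N=x\times T$, and \eqref{frame} gives
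\begin{equation}\label{ids}
\begin{gathered}
z'=iW,\qquad \im(\bar zz')=W\cdot z=N_3,\qquad \im(\overline WW')=N_3-k\psi,\\
\psi^2+\psi'^2+N_3^2=1,\qquad N_3'=k\psi',\qquad \psi''=-\psi-kN_3 .
\end{gathered}
\end{equation}
Also $z=i(\psi'n-N_3z')$ and $n=i(\psi z'-\psi'z)$. With $K=N_3+k\psi$, integration by parts yields
\begin{equation}\label{fM}
f_i:=\int_{\gamma_i}z=\int_{\gamma_i}KW,\qquad
M_i:=-\frac12\int_{\gamma_i}n=\int_{\gamma_i}\psi W .
\end{equation}

By symmetry, $O_i$ lies in an open hemisphere with horizontal pole. So $r>0$ on $\gamma$, and exactly two great circles through $\pm e_3$ are tangent to $\Gamma_i$, namely at the ends of $\gamma_i$. It follows from \eqref{ids} that $N_3>0$ in the interior of $\gamma_i$. Since $\zeta>0$, the proper subdomain $H$ is strictly stable with fixed boundary. Hence $N_3>0$ on $H$ away from the mirror arcs. On those arcs $N_3$ vanishes with non-zero gradient.

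The points $p_i=f_i/|f_i|\in O_i$ are distinct and in anticlockwise order, and $f_1+f_2+f_3=0$. In particular, no two of them are parallel.

\begin{lemma}\label{pinch}
On $H$ we have $|A|^2\psi^2\le2N_3^2$.
\end{lemma}

\begin{proof}
For horizontal $e\neq0$, the function $u_e=W\cdot e$ is odd and lies in $\ker Q$. The odd index is one, so $u_e$ has at most two nodal domains in $H$. As $H$ is a disk, $u_e$ cannot have alternating signs at four points of $\gamma$.

In the interior of $\gamma_j$ write $z=re^{i\theta}$ and $W=|W|e^{i\varphi}$. By \eqref{ids}, $\theta$ increases, we may take $|\varphi-\theta|<\pi/2$, and $\varphi'$ has the sign of $N_3-k\psi$.

Suppose that $\varphi$ is not monotone. By analyticity it has a strict local extremum $s_0$. For $e=ie^{i\varphi(s_0)}$, the function $u_e$ has the same sign on both sides of $s_0$. It has the opposite sign somewhere else, because $\int_\gamma Ku_e=\sum_j f_j\cdot e=0$. After turning $e$ slightly it has that opposite sign at $s_0$ too, which gives a forbidden alternation.

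Suppose next that $\varphi$ is non-increasing and non-constant, say on $\gamma_1$. Any two of its values differ by less than $\pi$. So by \eqref{fM}, for $e=ip_1$, the function $u_e$ passes from positive to negative along $\gamma_1$. Since $f_2\cdot e>0>f_3\cdot e$, it is positive somewhere on $\gamma_2$ and negative somewhere on $\gamma_3$. This is again forbidden. Thus $k\psi\le N_3$ on $\gamma$.

Extend $k$ to $H$ as $|A|/\sqrt2$, so that $|\nabla N_3|=k|\nabla\psi|$. The quotient $\chi=k\psi/N_3$ is continuous on $H$ and equals $1$ on the mirror arcs. Away from umbilic points $\Delta\log k=-|A|^2$, and so
\[
\Delta\log\chi=\frac{|\nabla\psi|^2}{\psi^2}\,(\chi^2-1).
\]
The maximum principle gives $\chi\le1$.
\end{proof}

\subsection{The size of the boundary curves}

Put
\[
\lambda_i=|\gamma_i|,\qquad \Psi_i=\int_{\gamma_i}\psi^2,\qquad
G_i=\int_{\gamma_i}\left(1-2x_{p_i}^2\right),
\]
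and let $\lambda=\sum\lambda_i$ and $\Psi=\sum\Psi_i$.

The second derivative of the area of $x+tV$ at $t=0$ is
\begin{equation}\label{areaform}
\mathcal A(V)=\int\left(|\la N,\nabla V\ra|^2+2\la N,\partial_1V\times\partial_2V\ra\right)\le\int|\nabla V|^2 ,
\end{equation}
where $\partial_1,\partial_2$ is a positive orthonormal frame (compare \cite{EM}). If $V=uN+X$ with $X$ tangent, the integrand of $\mathcal A(V)$ equals
\[
|\nabla u|^2-|A|^2u^2+\dv\left(X\dv X-\nabla_XX-2uAX\right).
\]
Integrating over $\Sigma$ and using \eqref{frame}, we obtain, with $\beta=\la V,x\ra$,
\begin{equation}\label{QA}
Q(u)=\mathcal A(V)-\int_{\partial\Sigma}\left(|V|^2+2\beta\,(\la V',T\ra-\beta)\right).
\end{equation}

\begin{lemma}\label{test}
\begin{itemize}
\item[$i)$] $Q$ is negative definite on a two-dimensional space $\mathcal N$ of even functions with $\int_{\Gamma_i}ku=0$ for each $i$.
\item[$ii)$] If $y\in\R^3$ and $\sum y_i|f_i|=0$, then $\sum G_iy_i^2\le0$.
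\end{itemize}
\end{lemma}

\begin{proof}
Fix $y$ as in $ii)$. For real $t,\omega_i,c_i$, let $V$ be harmonic with
\[
V=ty_ip_i+\omega_i\,e_3\times x+c_ix\quad\text{on }\Gamma_i .
\]
The function $u=\la V,N\ra$ is even, and $\int_{\Gamma_i}ku=-2ty_i|f_i|$. The vertical component of $V$ is odd, so four linear conditions make $V$ flux-free. When they hold, \eqref{areaform}, \eqref{QA} and Lemma \ref{flux} give
\[
\tfrac12Q(u)\le-t^2\sum G_iy_i^2-\sum\omega_i^2\int_{\gamma_i}(\psi'^2-\psi^2).
\]
Here the terms in $t\omega_i$ vanish because $p_i$ is parallel to $f_i$, and the terms containing $c_i$ cancel. We have $\int_{\gamma_i}(\psi'^2-\psi^2)=\int_{\gamma_i}k\psi N_3>0$. If $t$ and all $\omega_i$ vanish but some $c_i$ does not, the inequality is strict by Lemma \ref{flux}.

Taking $t=0$ proves $i)$. If $\sum G_iy_i^2>0$, we obtain a three-dimensional negative space of even functions with $\int_{\partial\Sigma}ku=0$. By (P$'$) the even index is then at least four, a contradiction.
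\end{proof}

\begin{proposition}\label{size}
We have $4\Psi\le\lambda\le2\pi$. On $\gamma$, we have $\psi^2\le3/4$ and $\psi^2\le3N_3^2$.
\end{proposition}

\begin{proof}
The bound $\lambda\le2\pi$ is Weinstock's argument \cite{Wei}. Choose a conformal map of $H$ onto the unit disk with mean zero on $\gamma$, extend it evenly, and apply Lemma \ref{basic}.

Now fix one arc $\gamma_i$, and drop the index $i$ until \eqref{G} is proved. By \eqref{ids}, $\psi$ is strictly concave. Let $\sigma=\psi(s_0)$ be its maximum. By \eqref{ids} and Lemma \ref{pinch}, $N_3$ is largest and $N_3/\psi$ is smallest at $s_0$. That is,
\begin{equation}\label{N3}
\frac{\sqrt{1-\sigma^2}}{\sigma}\,\psi\le N_3\le\sqrt{1-\sigma^2}.
\end{equation}

We claim that, for all points $s_1,s_2$ of the arc,
\begin{equation}\label{twopoint}
n(s_1)\cdot W(s_2)\le-\psi(s_2).
\end{equation}
The projected arc $z(\gamma)$ and the two radii through its ends form a simple closed curve. This curve is locally convex because $\varphi'\ge0$, so it bounds a convex region. Hence $z\cdot W(s_2)\le N_3(s_2)$ on the arc. For interior $s_2$, the round cap
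$\{v\in S^2:\la v,W(s_2)\ra>N_3(s_2)\}$
is therefore disjoint from $\Gamma$. It touches $\Gamma$ from inside at $s_2$, because $n\cdot W=-\psi$, so it lies in $O$. The sine of its radius is $\psi(s_2)/|W(s_2)|$. Since $\la N(s_1),\cdot\ra\le0$ on $O$, the claim follows.

Integrate \eqref{twopoint} in $s_1$ and use \eqref{fM}. Then either take $s_2=s_0$, where $|W|=1$, or integrate against $\psi(s_2)$. This gives
\begin{equation}\label{M}
|M|\ge\lambda\sigma/2,\qquad |M|^2\ge\lambda\Psi/2 .
\end{equation}

Next let $c=\sigma/(4\sqrt{1-\sigma^2})$. Since $N_3\le K\le2N_3$, \eqref{N3} gives $\psi/4\le cK\le\sigma/2$. Therefore $(\psi-cK)^2-\frac23\psi^2\le\sigma^2\omega(\psi/\sigma)$, where
\[
\omega(t)=\max\left\{\left(\tfrac12-t\right)_+^2,\ \tfrac9{16}t^2\right\}-\tfrac23t^2 .
\]
The function $\omega$ decreases on $[0,1]$, and $\int_0^1\omega=\frac{521}{2352}-\frac29<0$. By concavity, $\psi/\sigma$ lies above the tent function with peak at $s_0$, whose values are uniformly distributed in $[0,1]$. Hence
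\[
\int(\psi-cK)^2\le\tfrac23\Psi .
\]
By \eqref{fM} we have $2M\cdot p=-\int N_p$. Also $T_p=-W\cdot ip$ and $f\cdot ip=0$, so $M\cdot ip=-\int(\psi-cK)T_p$. The Cauchy--Schwarz inequality now gives
\begin{equation}\label{G}
\frac{G+\lambda}{2}=\int\left(N_p^2+T_p^2\right)\ge|M|^2\min\left\{\frac4\lambda,\frac3{2\Psi}\right\}.
\end{equation}

We restore the indices, and claim that $G_i<\lambda_i/2$ for each $i$. Wirtinger's inequality on $\Gamma_j$, whose length is less than $2\pi$, gives
\[
\int_{\gamma_j}x_{p_j}^2-\frac{|f_j|^2}{\lambda_j}\le\int_{\gamma_j}T_{p_j}^2\le\lambda_j-\int_{\gamma_j}x_{p_j}^2 .
\]
So $G_j\ge-|f_j|^2/\lambda_j\ge-|f_j|$ for every $j$. Suppose that $G_1\ge\lambda_1/2$, say. Then $\int_{\gamma_1}x_{p_1}^2\le\lambda_1/4$, and so $|f_1|\le\lambda_1/2\le G_1$. With $y_1=1/|f_1|$ and $y_2=y_3=-1/(|f_2|+|f_3|)$ we find
\[
\sum G_iy_i^2\ge\frac1{|f_1|}-\frac1{|f_2|+|f_3|}>0,
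\]
which contradicts Lemma \ref{test}. This proves the claim.

By the claim and \eqref{M}, the minimum in \eqref{G} must be $4/\lambda_i$. Hence $\sigma_i^2<3/4$ and $G_i\ge4\Psi_i-\lambda_i$. Together with \eqref{N3}, the first inequality gives the pointwise bounds. Finally, apply Lemma \ref{test} with $y_i=p_i\cdot e$ for two orthonormal horizontal vectors $e$, and add. This gives $\sum G_i\le0$, so $4\Psi\le\lambda$.
\end{proof}

\subsection{The conjugate surface}

Let $x^*:H\to\R^3$ be the conjugate minimal immersion, defined by $dx^*=dx\times N$. It has the same metric and normal as $x$, and hence the same form $\mathcal A$, which from now on is integrated over $H$. On $\gamma$ we have $(x^*)'=x$. The mirror arcs are mapped to vertical segments.

Call a smooth map $U:H\to\R^3$ \emph{admissible} if its horizontal part is constant on each mirror arc. The first variation of the length of $x^*(\gamma_i)$ in the direction $U$ is $\lambda_i\delta_i(U)$, where
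\[
\delta_i(U)=\frac1{\lambda_i}\int_{\gamma_i}\la U',x\ra .
\]
For triples we use the inner product $(\rho,\delta)=\sum\lambda_i\rho_i\delta_i$, and we write $\mathbf 1$ for the triple with all entries equal to one.

The first variation of the area of $x^*$ is $\int_{\partial H}\la U',x\ra=(\mathbf 1,\delta(U))$. So $x^*$ is a critical point of the functional $\mathrm{Length}(\gamma)-\mathrm{Area}(H)$, as in the classical thread problem. Along any path of admissible maps through $x^*$ with velocity $U$, the second derivative of this functional is
\[
Q^*(U)=\int_\gamma\left(|U'|^2-\la U',x\ra^2\right)-\mathcal A(U).
\]
Constants lie in the kernel of $Q^*$ and have $\delta=0$. So do the fields $dx^*(X)$ with $X$ tangent to $\partial H$, since they generate reparametrisations.

Let $\mathcal U_0$ be the space of admissible $U$ with $U'=0$ on $\gamma$. After subtracting a constant, such a $U$ is vertical on all of $\partial H$. Then $h=\la U,N\ra/N_3$ is smooth on $H$ and constant on each $\gamma_i$, and $U-he_3$ generates a reparametrisation. So, modulo the kernel,
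\begin{equation}\label{vert}
U=he_3,\qquad\text{and}\qquad Q^*(U)=-\int_HN_3^2|\nabla h|^2\le0 .
\end{equation}
For admissible $U$, define
\[
\overline Q(U)=\sup\{Q^*(U+U_0):U_0\in\mathcal U_0\}.
\]
The next proposition transfers the index hypothesis to $x^*$.

\begin{proposition}\label{dual}
If $U$ is admissible and $(\mathbf 1,\delta(U))=0$, then $\overline Q(U)\ge0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Every admissible $U$ satisfies}
\begin{equation}\label{D1}
\overline Q(U)\ge-(\delta(U),\delta(U)).
\end{equation}
After adding a reparametrisation, we may assume that $\la U',x\ra=\delta_i(U)$ on $\gamma_i$. Extend $U'|_\gamma$ equivariantly to $\partial\Sigma$. The extension has mean zero, so it equals $\partial_\nu V$ for an equivariant harmonic map $V\in H^1(\Sigma,\R^3)$.

The harmonic conjugate $\widetilde U$ of $V$ on $H$ satisfies $\widetilde U'=U'$ on $\gamma$, and its horizontal part is constant on each mirror arc. Thus $\widetilde U-U$ lies in the $H^1$-closure of $\mathcal U_0$. By \eqref{areaform} and Lemma \ref{basic},
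\[
\mathcal A(\widetilde U)\le\int_H|\nabla V|^2\le\int_\gamma|U'|^2 .
\]
As $\mathcal A$ is continuous on $H^1$, this proves \eqref{D1}.

\emph{Step 2. Changing the radii of the three boundary spheres.}
Consider an even Jacobi function $u$ and a triple $\rho$ such that
\begin{equation}\label{robin}
\partial_\nu u-u=-\rho_ik\quad\text{on }\Gamma_i .
\end{equation}
Choose an equivariant field $V=uN+X$, with $X$ tangent and $X=\rho_ix$ on $\Gamma_i$. The variation of the normal along $x+tV$ is $\dot N=-\nabla u+AX$. Since $u$ is a Jacobi function, the form $dV\times N+dx\times\dot N$ is closed. Let $U^u$ be a primitive on $H$. It is admissible, and
\[
(U^u)'=uN+(\rho_i+ku)x\quad\text{on }\gamma_i .
\]
To first order in $t$, the map $x^*+tU^u$ is the conjugate of $x+tV$. Differentiating the first variation of area gives $\mathcal A(U^u,U)=\int_\gamma\la U',V\ra$ for all admissible $U$. Therefore
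\begin{equation}\label{D2}
Q^*(U^u,U)=-(\rho,\delta(U)).
\end{equation}

Let $\delta=\delta(U^u)$, so that $\delta_i=\rho_i+\lambda_i^{-1}\int_{\gamma_i}ku$. By \eqref{vert} and \eqref{D2}, $\overline Q(U^u)=-(\rho,\delta)$. Hence \eqref{D1} gives
\begin{equation}\label{I1}
(\rho,\delta)\le(\delta,\delta).
\end{equation}

On the other hand, $Q(u)=2(\rho,\rho)-2(\rho,\delta)$ by \eqref{robin}. The function $u$, the function $\zeta$ and the space $\mathcal N$ are mutually $Q$-orthogonal. If $Q(u)\le0$, then (P) and the value of the even index force $u-c\zeta\in\ker Q$ for some $c$. This means that $\rho=c\mathbf 1$. Thus
\begin{equation}\label{I2}
(\rho,\delta)<(\rho,\rho)\quad\text{unless $\rho$ is a multiple of $\mathbf 1$}.
\end{equation}

\emph{Step 3. Conclusion.}
Let $\Lambda\subset\R^3\times\R^3$ be the space of pairs $[\rho,\delta]$ arising in Step 2. It has dimension three by the Fredholm alternative. By \eqref{D2}, $(\rho,\tilde\delta)=(\tilde\rho,\delta)$ for any two of its elements. Hence there are a subspace $P\subset\R^3$ and a symmetric map $S:P\to P$ with
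\[
\Lambda=\{[S\delta+\rho_0,\delta]:\delta\in P,\ \rho_0\in P^\perp\}.
\]
The choice $u=\zeta$ shows that $\mathbf 1\in P$ and $S\mathbf 1=\mathbf 1$. A non-zero eigenvalue $s$ of $S$ on $P\cap\mathbf 1^\perp$ satisfies $s\le1$ by \eqref{I1}, and $s<s^2$ by \eqref{I2}. So $S\le0$ on $P\cap\mathbf 1^\perp$.

Now let $U$ be as in the statement, and let $\delta=\delta(U)$. We may assume that $\overline Q(U)$ is finite. If $u$ gives a pair $[\rho_0,0]$, then
$\overline Q(U+tU^u)=\overline Q(U)-2t(\rho_0,\delta)$.
By \eqref{D1} this is bounded below in $t$. Hence $\delta\in P$. Choosing instead $u$ with pair $[S\delta,\delta]$, we get from \eqref{D2} and \eqref{D1}
\[
\overline Q(U)=\overline Q(U-U^u)-(S\delta,\delta)\ge0 .\qedhere
\]
\end{proof}

To use Proposition \ref{dual} we need lower bounds for the area of surfaces near $x^*$. They come from Calabi's duality between minimal and maximal graphs \cite{Cal}.

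Let $\xi:H\to\mathbb C$ be $i$ times the horizontal part of $x^*$. It is constant on each mirror arc, $\xi'=iz$ on $\gamma$, and $\partial_\nu\xi=-iz'$ on $\partial H$. The map $(\xi,\psi)$ into Minkowski space induces $N_3^2$ times the metric of $H$. Both $z$ and $\xi$ have Jacobian $N_3$.

The curve $\xi(\partial H)$ has a monotone tangent angle that turns once, so it bounds a convex domain $D$. By a degree argument, $\xi$ maps the interior of $H$ diffeomorphically onto $D$. Put
\[
g=\psi\psi',\qquad \Xi=\xi+igz\quad\text{on }\gamma,\qquad I=\int_H(\xi\cdot z)N_3 ,
\]
and fix the additive constant in $\xi$ by requiring $\int_\gamma\Xi/r^2=0$.

\begin{lemma}\label{Jneg}
We have
\[
J:=\int_\gamma\left(\frac{|\Xi|^2}{r^2}+\psi^4-2g^2\right)-4I-2\int_H\psi^2\le0 .
\]
\end{lemma}

\begin{proof}
Let $w=|\xi|^2$. For a unit $e\in\mathbb C$, apply the special conformal transformations of Minkowski space
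\begin{gather*}
\xi_t=\ell_t\left(\xi+\tfrac t2(w-\psi^2)e\right),\qquad \psi_t=\ell_t\psi,\\
\ell_t=\left(1+t\,e\cdot\xi+\tfrac{t^2}4(w-\psi^2)\right)^{-1}.
\end{gather*}
They multiply the induced metric by $\ell_t^2$. On each mirror arc, $\xi_t$ is constant and $\psi_t=0$.

Let $X_t=(-i\xi_t,h_t)$ be a smooth path with $X_0=x^*$ and
\[
h_t'=\frac{\psi_t|\xi_t'|}{\sqrt{1-\psi_t^2}}\quad\text{on }\gamma .
\]
Then $|X_t'|=|\xi_t'|/\sqrt{1-\psi_t^2}$ on $\gamma$. In the local coordinate $\xi_t$, Cauchy--Schwarz gives
\[
\sqrt{1+|Dh_t|^2}\ge\sqrt{1-|D\psi_t|^2}+\det(D\psi_t,Dh_t),
\]
with equality at $t=0$. By Stokes' theorem the last term integrates to $\int_\gamma\psi_th_t'$. Hence
\[
\mathrm{Area}(X_t)-\mathrm{Length}(X_t|_\gamma)\ge
\mathcal J_e(t):=\int_H\ell_t^2N_3^2-\int_\gamma\sqrt{1-\psi_t^2}\,|\xi_t'| ,
\]
again with equality at $t=0$. This remains true when we add $th$ to $h_t$, with $h$ constant on each $\gamma_i$. By \eqref{vert}, the velocity $U$ of $X_t$ satisfies $\overline Q(U)\le-\mathcal J_e''(0)$.

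On $\gamma$ we have $|\xi_t'|^2=\ell_t^2r^2+2\ell_t\ell_t'g+\ell_t'^2\psi^2$. It follows that
\[
(\mathbf 1,\delta(U))=-e\cdot\int_\gamma\Xi/r^2=0 .
\]
So $\mathcal J_e''(0)\le0$ by Proposition \ref{dual}.

Now expand $\ell_t=1-t\,e\cdot\xi+t^2\left((e\cdot\xi)^2-\frac14(w-\psi^2)\right)+O(t^3)$, and add the results for $e=1$ and $e=i$. We obtain
\begin{multline}\label{raw}
0\ge\int_H(4w+2\psi^2)N_3^2+\int_\gamma\frac{|\Xi|^2}{r^2}\\
-\int_\gamma\left(2w-4w\psi^2+2\psi^2-3\psi^4+2gw'+2g^2\right).
\end{multline}

It remains to identify the right-hand side with $J$. We have $\Delta w=\Delta r^2=2(1+N_3^2)$ and $\Delta\psi^2=2(1-N_3^2)$. Also $\partial_\nu w=2\im(\bar\xi z')$, which equals $2r^2-w''$ on $\gamma$. By Stokes' theorem,
\[
\int_{\partial H}r^2\im(\bar\xi\,dz)=2I+\int_Hr^2(1+N_3^2).
\]
Green's formula for the pairs $w,r^2$ and $w,\psi^2$ then gives
\begin{align*}
\int_Hw(1+N_3^2)&=\int_\gamma wr^2-2I,\\
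\int_Hw(1-N_3^2)&=\int_H\psi^2(1+N_3^2)+\int_\gamma\left(w\psi^2-r^2\psi^2-gw'\right).
\end{align*}
Subtracting these and substituting in \eqref{raw} proves the lemma.
\end{proof}

\subsection{The final estimate}

The next proposition contradicts Lemma \ref{Jneg}, and so completes the proof of the Theorem.

\begin{proposition}
We have $J>0$.
\end{proposition}

\begin{proof}
Put $\Pi=\int_\gamma\psi^2N_3$ and
\[
a=2|D|=2\int_HN_3=\int_\gamma\xi\cdot z=\int_{\partial H}\im(\bar z\,dz).
\]

\emph{Step 1. Consequences of Lemma \ref{pinch}.}
On $\gamma$ we have $0\le-\psi\psi''\le1-\psi'^2$. Multiply the second inequality by $1$, by $\psi^2$ and by $-\psi\psi''$, and integrate by parts. Since $\int_\gamma g'^2=\int_\gamma(\psi^2\psi''^2+\frac13\psi'^4)$, we find
\begin{equation}\label{bd}
\int_\gamma g'^2\le\int_\gamma\psi'^2\le\frac\lambda2,\qquad\int_\gamma g^2\le\frac\Psi4 .
\end{equation}

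On $H$ we have $\psi|\nabla N_3|\le N_3|\nabla\psi|$ and $|\nabla\psi|^2=1-N_3^2$. For a decreasing function $F$, the divergence theorem applied to $\psi^jF(N_3)\nabla\psi$ therefore gives
\[
\int_\gamma\psi^{j+1}F(N_3)\ge\int_H\psi^{j-1}\Bigl(jF(N_3)+N_3\frac{dF}{dt}(N_3)\Bigr)(1-N_3^2).
\]
Take $j=1$, $F(t)=1/(1+t)$, and then $j=3$, $F(t)=1/(3+2t)$. This yields
\begin{equation}\label{int}
\int_H(1-N_3)^2\le\int_\gamma\frac{\psi^2}{1+N_3},\qquad
\int_H\psi^2(1-N_3)\le\int_\gamma\frac{\psi^4}{3+2N_3}.
\end{equation}
Since $\int_H(1+N_3^2)=\int_H|\nabla z|^2=\lambda-\Psi$, we also get
\begin{equation}\label{eps}
0<\varepsilon:=\lambda-a=\Psi+\int_H(1-N_3)^2\le\int_\gamma\psi^2\Bigl(1+\frac1{1+N_3}\Bigr).
\end{equation}

\emph{Step 2. The interior terms of $J$.}
The form $z\cdot d\xi$ is closed and vanishes along $\partial H$. Let $Y$ satisfy $dY=-z\cdot d\xi$ and $Y=0$ on $\partial H$. Then $\Delta Y=-2N_3$, so $Y\ge0$, and $\partial_\nu Y=-\im(\bar zz')$.

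As a function on $D$, $Y$ has gradient $-z$. Hence $I=2\int_DY=2\int_HYN_3$. The Saint-Venant inequality \cite{Pol} states that $\int_D(4v-|\nabla v|^2)\le|D|^2/(2\pi)$ for all $v\in H^1_0(D)$. For $v=Y$ it reads
\begin{equation}\label{SV}
2I\le\frac{a^2}{8\pi}+\int_Hr^2N_3 .
\end{equation}
Since $\im(\bar zz')\ge0$ on $\partial H$, we also have
\begin{equation}\label{r2}
4\int_Hr^2N_3=\int_{\partial H}r^2\im(\bar z\,dz)\le a-\Pi .
\end{equation}
Green's formula for the pairs $Y,r^2$ and $Y,\psi^2$ gives
\[
\int_HY(1+N_3^2)=\int_Hr^2N_3,\qquad 2\int_H\psi^2N_3=\Pi-2\int_HY(1-N_3^2).
\]
As $1-N_3^2\ge(1-N_3)^2$, it follows that $2\int_H\psi^2N_3\le\Pi+2I-2\int_Hr^2N_3$. Combining this with \eqref{SV}, \eqref{r2}, \eqref{int} and $\lambda\le2\pi$, we obtain
\begin{equation}\label{inner}
4I+2\int_H\psi^2\le\frac{3a^2}{4\lambda}+\frac a4+\frac34\Pi+\int_\gamma\frac{2\psi^4}{3+2N_3}.
\end{equation}

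\emph{Step 3. The term containing $\Xi$.}
Let $m=\Psi/\lambda$, so that $m\le1/4$ by Proposition \ref{size}. On $\gamma$ write $z=re^{i\theta}$, where $\theta'=N_3/r^2$ and $r'=-g/r$. We use $|\Xi|^2/r^2\ge2\,\Xi\cdot Z-r^2|Z|^2$ with
\[
Z=z-m\Bigl(\frac{gz}{r^2}\Bigr)'=\frac{e^{i\theta}}r\Bigl(r^2-m\Bigl(g'+\frac{g^2}{r^2}\Bigr)-img\theta'\Bigr).
\]
Integration by parts gives
\begin{gather*}
\int_\gamma\Xi\cdot Z=a-m\int_\gamma g^2\theta',\qquad \int_\gamma r^2g'=2\int_\gamma g^2,\\
\int_\gamma\Bigl(g'+\frac{g^2}{r^2}\Bigr)^2=\int_\gamma\Bigl(g'^2-\frac{g^4}{3r^4}\Bigr)\le\frac\lambda2 .
\end{gather*}
Since $r^2=\psi'^2+N_3^2$, we have $|\psi'|\theta'\le1/2$. Thus $g^2\theta'^2\le\psi^2/4$ and $2g^2\theta'\le\psi^2|\psi'|\le g^2+\psi^2/4$. Altogether,
\begin{equation}\label{outer}
\int_\gamma\frac{|\Xi|^2}{r^2}\ge2a-\int_\gamma r^4+5m\int_\gamma g^2-\Bigl(\frac{3m}4+\frac{m^2}4\Bigr)\Psi .
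\end{equation}

\emph{Step 4. Conclusion.}
For a function $F$ on $\gamma$ write $\{F\}=\Psi^{-1}\int_\gamma\psi^2F$. Put $t=N_3$ and $\eta=1/(1+t)$. By \eqref{bd}, $\{\psi'^2\}\le1/4$. We have
\[
2a-\frac{3a^2}{4\lambda}-\frac a4=\lambda-\frac\varepsilon4-\frac{3\varepsilon^2}{4\lambda},
\qquad \lambda-\int_\gamma r^4+\int_\gamma\psi^4=2\Psi .
\]
So \eqref{eps}, \eqref{inner} and \eqref{outer} give
\begin{multline*}
\frac J\Psi\ge2-\Bigl\{\frac{1+\eta}4+\frac{3t}4+\frac{2\psi^2}{3+2t}+2\psi'^2\Bigr\}\\
-m\Bigl(\frac34\{1+\eta\}^2+\frac34+\frac m4-5\{\psi'^2\}\Bigr).
\end{multline*}
The last bracket is positive, so we may replace $m$ by $1/4$. By Jensen's inequality we may also replace $\{1+\eta\}^2$ by $\{(1+\eta)^2\}$.

Since $t\eta\le t/3+1/5$ and $t\eta^2\le1/4$,
\[
\frac{3t}4+\frac{1+\eta}4+\frac3{16}(1+\eta)^2=\frac54-\frac t4+t^2\Bigl(\eta+\frac3{16}\eta^2\Bigr)\le\frac54+\frac{t^2}3 .
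\]
Moreover $\frac34\{\psi'^2\}\le\frac1{12}+\frac5{12}\{1-\psi^2-t^2\}$. We arrive at $J\ge\Psi\{E\}$, where
\[
E=\frac3{64}+\frac{t^2}{12}-\psi^2\Bigl(\frac2{3+2t}-\frac5{12}\Bigr).
\]

We check that $E>0$, using the pointwise bounds of Proposition \ref{size}. If $t\ge1/2$, then $\psi^2\le3/4$ gives
\[
E\ge\frac3{64}+\frac1{48}-\frac1{16}=\frac1{192}.
\]
If $t\le1/2$, then $2/(3+2t)\le(2-t)/3$, and $\psi^2\le3t^2$ gives
\[
E\ge\frac3{64}-\frac23t^2+t^3\ge\frac3{64}-\frac{32}{729}>0 .
\]
Hence $J>0$.
\end{proof}

\end{document}
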